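\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BdR}{\mathbb{B}_{\mathrm{dR}}}
\newcommand{\BdRp}{\mathbb{B}^+_{\mathrm{dR}}}
\newcommand{\BpdR}{\mathbb{B}_{\mathrm{pdR}}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}_{\mathrm{dR}}}
\newcommand{\rB}{\mathrm{B}}
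\newcommand{\Blog}{\mathrm{B}_{\log}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\eh}{\mathrm{\acute{e}h}}
\newcommand{\pe}{\mathrm{pro\acute{e}t}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rra}{\longrightarrow}
\newcommand{\sHom}{R\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{De Rham cohomology of rigid analytic spaces from pro-\'etale cohomology}
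\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We recover the filtered de Rham cohomology of an arbitrary rigid space over a $p$-adic field, with its multiplication, from its ordinary $p$-adic pro-\'etale cohomology regarded as a v-sheaf. We also recover Hyodo--Kato cohomology, with no finite rank assumption in the smooth partially proper case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}

Let $K$ be a complete discretely valued extension of $\Qp$ with perfect residue field, let $C$ be its completed algebraic closure, and let $G_K$ be its absolute Galois group.
For a smooth proper rigid space $X$ over $K$, Scholze's comparison theorem \cite{Sch13} gives a filtered isomorphism
\[
\rH^i_\dR(X)\simeq \bigl(\rH^i_\pe(X_C,\Qp)\otimes_{\Qp}\rB_\dR\bigr)^{G_K}.
\]
So a single functor, independent of $X$, turns \'etale cohomology into de Rham cohomology.

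When $X$ is not proper, its pro-\'etale cohomology is usually infinite dimensional, already for the affine line.
One may still ask for such a functor.
The closest results are the following.
\begin{enumerate}[(1)]
\item Colmez and Nizio{\l} \cite{CN21} formulated $C_\dR$ and $C_{\mathrm{st}}$ conjectures for smooth dagger varieties. These predict in particular that $\rH^i_\dR(X)$ is dual to $\Hom_{G_K}(\rH^i_\pe(X_C,\Qp),\rB_\dR)$.
They proved them for proper varieties, Stein varieties and several other classes.
However, Colmez, Nizio{\l} and Shao \cite{CNS26} recently showed that the $C_{\mathrm{st}}$ conjecture fails for a family of elliptic curves over a disc.

\item For $X$ smooth and partially proper, Colmez, Gilles, Li and Nizio{\l} \cite{CGLN26} recover the filtered de Rham complex from \emph{compactly supported} pro-\'etale cohomology, regarded as a functor on perfectoid spaces. Their formula is a derived Hom into a period sheaf.
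They also recover Hyodo--Kato cohomology if it has finite rank, and the multiplication conditionally on a compatibility of traces.
For ordinary cohomology they point out that no derived statement is known, even for Stein spaces (\cite[\S 1.1.2]{CGLN26}). Their method meets the derived duals of nuclear Fr\'echet spaces, which are badly behaved.

\item In the opposite direction, Bosco \cite{Bos23} expresses the pro-\'etale cohomology of quasi-compact, possibly singular, rigid spaces through Hyodo--Kato and de Rham cohomology.
\end{enumerate}

The purpose of this article is to construct the missing functor for ordinary cohomology.
It works for every rigid space, with no smoothness, partial properness or finiteness assumption.

\subsection{Main results}
Let $\cD(K)$ be the derived $\infty$-category of sheaves of $\Qp$-modules on the v-site of perfectoid spaces over $K$.
For a rigid space $f:X\to\Spa(K)$ we put
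\[
\RR(X):=Rf_{v*}\Qp\in\cD(K).
\]
This is pro-\'etale cohomology regarded as a functor on perfectoid spaces. Its value on $\Spa(C)$ is $R\Gamma_\pe(X_C,\Qp)$ with its Galois action.

On the other side, let $F^aR\Gamma_\dR(X):=R\Gamma(X_\eh,\Omega_\eh^{\geq a})$ be Guo's \'eh de Rham cohomology \cite{Guo19}.
For smooth $X$ it is the usual de Rham complex with its Hodge filtration.
In general its underlying complex is the infinitesimal cohomology of $X$ (\cite{Guo21}).
Finally, let $\BpdR=\BdR[\log t]$ be the sheaf version of Fontaine's ring \cite{Fon04}, filtered by $F^a\BpdR=(F^a\BdR)[\log t]$.

\begin{theorem}\label{main1}
Let $X$ be any rigid space over $K$.
\begin{enumerate}[label=\upshape{(\roman*)}]
\item \emph{De Rham cohomology (Theorem \ref{general}):} There are $K$-linear isomorphisms, natural in $X$ and compatible as $a\in\ZZ$ varies,
\[
F^aR\Gamma_\dR(X)\simeq R\Hom_{\cD(K)}\bigl(\BpdR/F^{-a}\BpdR,\ \RR(X)\bigr)[2].
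\]
\item \emph{Hodge cohomology (Theorem \ref{general}):} On graded pieces they give
\[
R\Gamma(X_\eh,\Omega^a_\eh)[-a]\simeq R\Hom_{\cD(K)}\bigl(\hO(-a-1)[\log t],\ \RR(X)\bigr)[2].
\]
\item \emph{Multiplication (Theorem \ref{mult}):} There is a lax symmetric monoidal functor $\bD$ from $\cD(K)$ to filtered complexes over $K$, with a natural isomorphism of filtered $\mathbb{E}_\infty$-algebras
\[
F^\bullet R\Gamma_\dR(X)\simeq\bD^\bullet(\RR(X)).
\]
\item \emph{Coefficients (Theorem \ref{smooth}):} Assume $X$ is smooth, and let $\LL$ be a de Rham local system with associated filtered connection $E$. Then
\[
R\Gamma\bigl(X,F^a(E\otimes\Omega^\bullet_X)\bigr)\simeq R\Hom_{\cD(K)}\bigl(\BpdR/F^{-a}\BpdR,\ Rf_{v*}\LL\bigr)[2].
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Relation to compact supports]
Here the period sheaf is the source of the Hom, whereas in \cite{CGLN26} it is the target.
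This is why no dual of a Fr\'echet space appears.
For smooth partially proper spaces, part (i) is formally the Poincar\'e dual of the formula of \cite{CGLN26}, but the proof uses no duality on $X$.
We do not prove a formula for Homs \emph{out of} $\RR(X)$.
Like \cite{CGLN26}, who use a topologically enriched variant of $\cD(K)$, we need cohomology as a functor on perfectoid spaces and not only its value on $C$.
\end{remark}

\begin{remark}[Completion at infinity]
The reason behind Theorem \ref{main1} is that $\BdRp$-cohomology is a completion of $\Qp$-cohomology.
We define a Bousfield localization $M\mapsto M^\wedge$ of $\cD(K)$, which plays the role of completion at the point $\infty$ of the Fargues--Fontaine curve. We then show that
\[
(Rg_*\LL)^\wedge\simeq Rg_*(\LL\otimes\BdRp)
\]
for every morphism $g$ and every local system $\LL$ (Theorem \ref{completion}).
This replaces the primitive comparison theorem for non-proper maps.
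The essential input is the computation of extensions between Banach--Colmez spaces by Ansch\"utz and Le Bras \cite{ALB}, which builds on \cite{LB18}.
\end{remark}

\begin{corollary}
If $X$ and $Y$ are smooth affinoid spaces over $K$ and the $\mathbb{E}_\infty$-algebras $\RR(X)$ and $\RR(Y)$ are isomorphic, then $X\simeq Y$.
\end{corollary}
\begin{proof}
By Theorem \ref{main1}.(iii), the $K$-algebra $\cO(X)$ is $\rH^0(\gr^0\bD(\RR(X)))$. Every $K$-algebra homomorphism of affinoid algebras is continuous.
\end{proof}

We now turn to Hyodo--Kato cohomology, for which we use the definition of \cite{Bos23}. It is a complex of solid vector spaces over $\breve F=W(\bar k)[1/p]$, where $\bar k$ is the residue field of $C$.
A \emph{finite $(\varphi,N,G_K)$-module} is a finite dimensional $(\varphi,N)$-module over $\breve F$ with a compatible semilinear action of $G_K$ that is trivial on an open subgroup of the inertia.
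We say that $X$ is \emph{of pro-finite type} if each $\rH^i_\HK(X_C)$ is the limit of a sequence of finite $(\varphi,N,G_K)$-modules whose slopes lie in a fixed bounded interval.
This holds for connected smooth partially proper spaces that are countable at infinity. Indeed, such a space is exhausted by quasi-compact dagger varieties, whose $i$-th Hyodo--Kato groups are finite with slopes in $[0,i]$ (see \cite{CN21} and \cite[\S 3]{Bos23}).

Let $\rB_e$ and $\Blog$ be the period rings of \cite{FF18}, recalled in Section \ref{sec HK}. There we attach to each $M\in\cD(K)$ condensed $\rB_e$-modules with $G_K$-action
\[
\bV^i(M)=\colim_n\ \mathrm{Ext}^{i+1}_{\Spa(C)}\bigl(\BdRp/(\Qp+F^n\BdR),\ M\bigr).
\]

\begin{theorem}\label{main2}
Let $X$ be a connected paracompact rigid space over $K$ of pro-finite type.
Then there is a natural isomorphism, compatible with $\varphi$, $N$ and $G_K$,
\[
\rH^i_\HK(X_C)^\vee\simeq\Hom_{\rB_e}\bigl(\bV^i(\RR(X)),\ \Blog[1/t]\bigr)^{\mathrm{sm}}.
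\]
Here $\vee$ is the continuous dual, $\Hom$ denotes maps of condensed modules, and $\mathrm{sm}$ denotes the vectors fixed by an open subgroup of the inertia.
\end{theorem}

This has the shape predicted in \cite{CN21}, with $\rH^i_\pe(X_C,\Qp)$ replaced by $\bV^i(\RR(X))$.

\subsection{Summary of sections}
In Section \ref{sec period} we compute two derived Homs between period sheaves.
Section \ref{sec completion} introduces the completion at infinity.
In Section \ref{sec smooth} we prove the de Rham formula for smooth spaces, using the Poincar\'e lemma.
Section \ref{sec eh} extends it to singular spaces by \'eh descent and treats the multiplication.
Theorem \ref{main2} is proved in Section \ref{sec HK}.

Rigid spaces are separated adic spaces locally of finite type over $K$.
We fix a cutoff cardinal as in \cite[\S 4]{Sch17}.
Tensor products of complexes are derived, and are taken over the sheaf $\Qp$ of continuous $\Qp$-valued functions unless another ring is indicated.

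\section{Period sheaves on the v-site}\label{sec period}
We first fix notation, and then extract what we need from the theorem of Ansch\"utz and Le Bras.

\subsection{Period sheaves and the curve}

\noindent\textbf{The v-site.}
Let $Y$ be a v-sheaf on perfectoid spaces over $K$, for example the final sheaf $\Spd(K)$ or the sheaf represented by a rigid space.
We write $\cD(Y)$ for the derived $\infty$-category of $\Qp$-modules on the localized site $Y_v$.
For a map $g:Y'\to Y$ the functor $g^*$ is restriction. It commutes with limits, colimits and internal Homs, and we omit it from the notation.
By adjunction,
\begin{equation}\label{adj}
\sHom(M,Rg_*N)\simeq Rg_*\sHom(M,N).
\end{equation}
A \emph{local system} is a finite locally free $\Qp$-module.

We have the completed structure sheaf $\hO$ and the period sheaves $\BdRp\subset\BdR$, which are sheaves of $K$-algebras.
For $a\leq b$ put $\BB^{[a,b)}=F^a\BdR/F^b\BdR$.
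This sheaf is a successive extension of the $\hO(j)$ with $a\leq j<b$, so it has no higher cohomology on affinoid perfectoid spaces (\cite[\S 8]{Sch17}).
It follows that $F^a\BdR=R\varprojlim_b\BB^{[a,b)}$.

\noindent\textbf{The curve.}
For a perfectoid space $S$ over $K$, let $\FF_S$ be the Fargues--Fontaine curve of $S^\flat$ for the field $\Qp$.
The untilt $S$ defines a Cartier divisor $\infty$ on it, and the completion along $\infty$ is $\BdRp$.
If $\cE$ is a family of perfect complexes on the curves $\FF_S$, compatible with pullback, then
\[
R\tau_*\cE:\ S\longmapsto R\Gamma(\FF_S,\cE)
\]
is an object of $\cD(K)$, and $R\tau_*\cO=\Qp$ (\cite[\S II.2]{FS21}).

Put $\cT^{[a,b)}=\cO(-a\infty)/\cO(-b\infty)$.
From this presentation we get
\begin{equation}\label{dual}
R\tau_*\cT^{[a,b)}=\BB^{[a,b)},\qquad (\cT^{[-b,-a)})^\vee=\cT^{[a,b)}[-1].
\end{equation}
For $n\geq0$ the complex $\mathbb{U}_n:=R\tau_*\cO(n\infty)$ is therefore a sheaf, and it sits in an exact sequence
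\[
0\rra\Qp\rra\mathbb{U}_n\rra\BB^{[-n,0)}\rra0.
\]
The union $\BB_e:=\colim_n\mathbb{U}_n$ is a sheaf of rings, with a ring map to $\BdR$.

\begin{lemma}\label{fund}
The cone of $\Qp\to\BdRp$ underlies a complex of $\BB_e$-modules.
\end{lemma}
\begin{proof}
The sequences above give $\BB_e/\Qp\simeq\BdR/\BdRp$.
So the square formed by these four sheaves is homotopy cocartesian, and $\Cone(\Qp\to\BdRp)\simeq\Cone(\BB_e\to\BdR)$.
\end{proof}

\subsection{Extensions of period sheaves}

\begin{theorem}[{Ansch\"utz--Le Bras, \cite[\S 3]{ALB}}]\label{ALB}
For every perfectoid space $S$ over $K$, the functor $R\tau_*$ from perfect complexes on $\FF_S$ to $\cD(S)$ is fully faithful.
\end{theorem}

Letting $S$ vary, we see that the natural map
\begin{equation}\label{ff}
R\tau_*(\cE^\vee\otimes_{\cO}\cF)\rra\sHom(R\tau_*\cE,R\tau_*\cF)
\end{equation}
is an isomorphism for all families $\cE$ and $\cF$ as above.

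\begin{proposition}\label{ext}
Let $\LL$ be a local system on a v-sheaf $Y$ over $K$.
\begin{enumerate}[label=\upshape{(\roman*)}]
\item There are $\BdRp$-linear isomorphisms, compatible as $a$ varies,
\[
\sHom(\BdR/F^{-a}\BdR,\LL)\simeq\LL\otimes F^a\BdR[-1].
\]
\item We have $\sHom(\BB_e,\LL\otimes\BdRp)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\LL$ is dualizable, we may assume $\LL=\Qp$.

(i) By (\ref{dual}) and (\ref{ff}), we have $\sHom(\BB^{[-b,-a)},\Qp)\simeq\BB^{[a,b)}[-1]$.
The map (\ref{ff}) is natural in $\cE$, so these isomorphisms are $\BdRp$-linear and compatible with changes of $a$ and $b$.
Both sides live in one degree, so there is no higher coherence to check.
Now write $\BdR/F^{-a}\BdR=\colim_b\BB^{[-b,-a)}$ and take the derived limit over $b$.

(ii) By (\ref{ff}), we have $\sHom(\mathbb{U}_n,\hO)\simeq R\tau_*\bigl(\cO(-n\infty)|_\infty\bigr)$.
The transition maps are induced by the inclusions $\cO(-(n+1)\infty)\subset\cO(-n\infty)$, which vanish on the divisor $\infty$.
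Hence $\sHom(\BB_e,\hO)=R\varprojlim_n\sHom(\mathbb{U}_n,\hO)=0$.
The vanishing is preserved by twists, extensions and derived limits, so it holds for $\BdRp$.
\end{proof}

\section{Completion at infinity}\label{sec completion}
Derived completion along an element $x$ of a ring $A$ is the localization that kills the $A[1/x]$-modules; see \cite{DG02} for the general formalism.
We imitate this, with $\BB_e$ in the role of $A[1/x]$.

\subsection{Complete objects}
\begin{definition}
An object $N\in\cD(Y)$ is \emph{complete} if $\sHom(\BB_e,N)=0$.
\end{definition}

\begin{lemma}\label{loc}
\leavevmode
\begin{enumerate}[label=\upshape{(\roman*)}]
\item The inclusion of the complete objects has a left adjoint $M\mapsto M^\wedge$. As an endofunctor of $\cD(Y)$ it is lax symmetric monoidal, and it takes an $\mathbb{E}_\infty$-algebra $A$ to the initial complete $A$-algebra.
\item If $M$ underlies a complex of $\BB_e$-modules, then $M^\wedge=0$.
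\item For any $g:Y'\to Y$, the functor $Rg_*$ preserves complete objects.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The complete objects form the right orthogonal of the set of shifts of the objects $\BB_e\otimes\Qp[S]$, for $S\in Y_v$.
So the left adjoint exists by \cite[Proposition 5.5.4.15]{Lu09}.
If $N$ is complete, then so is $\sHom(M,N)$ for every $M$.
Thus the objects killed by completion form a tensor ideal, and the remaining assertions follow from \cite[Proposition 2.2.1.9]{Lu17}.

(ii) For complete $N$ we have $R\Hom(M,N)=R\Hom_{\BB_e}(M,\sHom(\BB_e,N))=0$.

(iii) This is (\ref{adj}).
\end{proof}

\subsection{The completion of pro-\'etale cohomology}
\begin{theorem}\label{completion}
Let $g:Y'\to Y$ be any map of v-sheaves over $K$, and let $\LL$ be a local system on $Y'$.
\begin{enumerate}[label=\upshape{(\roman*)}]
\item The natural map $Rg_*\LL\to Rg_*(\LL\otimes\BdRp)$ identifies its target with $(Rg_*\LL)^\wedge$. For $\LL=\Qp$ this is an identification of $\mathbb{E}_\infty$-algebras.
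\item There are natural isomorphisms, compatible as $a$ varies,
\[
\sHom(\BdR/F^{-a}\BdR,Rg_*\LL)[1]\simeq Rg_*(\LL\otimes F^a\BdR).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(i) The target is complete by Proposition \ref{ext}.(ii) and Lemma \ref{loc}.(iii).
By Lemma \ref{fund}, the cone of the map is the direct image of a complex of $\BB_e$-modules.
It is thus a complex of $\BB_e$-modules on $Y$, and its completion vanishes by Lemma \ref{loc}.(ii).
For $\LL=\Qp$ the map is a map of algebras, so the last assertion follows from Lemma \ref{loc}.(i).

(ii) Combine (\ref{adj}) with Proposition \ref{ext}.(i).
\end{proof}

In particular $\Qp^\wedge=\BdRp$, so completion is a lax symmetric monoidal functor to $\BdRp$-modules.

\section{De Rham cohomology of smooth spaces}\label{sec smooth}
It remains to pass from the cohomology of $F^a\BdR$ to de Rham cohomology.
The two differ by the class of $\log\chi$, where $\chi$ is the cyclotomic character.
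As in \cite{Fon04} and \cite{CGLN26}, we remove it by adjoining $\log t$.

\subsection{Adjoining $\log t$}
Let $\Lambda=\Qp[\ell]$, where $\ell=\log t$ is a variable and $\sigma(\ell)=\ell+\log\chi(\sigma)$ for $\sigma\in G_K$.
The polynomials of degree at most $m$ form a local system $\Lambda_m$ on $\Spd(K)$, and we regard $\Lambda$ as the sheaf $\colim_m\Lambda_m$.
By definition $M[\log t]=M\otimes\Lambda$.

The equivariant operator $u=d/d\ell$ is surjective on $\Lambda$, and $\ker(u^{m+1})=\Lambda_m$.
By Taylor's formula, the dual $\Lambda_m^\vee$ is $\Qp[u]/u^{m+1}$, with $\sigma$ acting by $\exp(-u\log\chi(\sigma))$.
For $N\in\cD(Y)$ we consider the complex of $\Qp[u]$-modules
\[
P(Y,N):=R\Hom_{\cD(Y)}(\Lambda,N)=R\varprojlim_mR\Gamma(Y_v,N\otimes\Lambda_m^\vee).
\]
Let $f:X\to\Spa(K)$ be a rigid space and $\LL$ a local system on $X$. Theorem \ref{completion}.(ii) and the tensor-Hom adjunction give
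\begin{equation}\label{reduce}
R\Hom_{\cD(K)}(\BpdR/F^{-a}\BpdR,Rf_{v*}\LL)[2]\simeq P(X,\LL\otimes F^a\BdR)[1].
\end{equation}

\begin{lemma}\label{logt}
There is a natural distinguished triangle
\[
P(Y,N)\rra P(Y,N)[1/u]\rra\colim_mR\Gamma(Y_v,N\otimes\Lambda_m)\xrightarrow{\ \delta\ }P(Y,N)[1].
\]
On the term $m=0$, the map $\delta$ is the connecting map $\delta_0$ of the triangle
\[
P(Y,N)\xrightarrow{\ u\ }P(Y,N)\rra R\Gamma(Y_v,N).
\]
\end{lemma}
\begin{proof}
Write $P=P(Y,N)$.
The cone of $P\to P[1/u]$ is the colimit of the cones of $u^{m+1}:P\to P$.
The latter cone is $R\Hom(\Lambda_m,N)$, and the transition maps are induced by $u:\Lambda_{m+1}\to\Lambda_m$.
For $x,y\in\Lambda_m$ the polynomial
\[
\langle x,y\rangle_m=\sum_{j=0}^m(-1)^j\,u^j(x)\,u^{m-j}(y)
\]
has zero derivative. So it defines an invariant pairing, which is perfect because it is antidiagonal in the basis of monomials.
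For $x\in\Lambda_m$ and $y\in\Lambda_{m+1}$ we have $\langle x,y\rangle_{m+1}=\langle x,u(y)\rangle_m$.
Thus the pairings identify $\Lambda_m^\vee$ with $\Lambda_m$, and the transpose of $u$ with the inclusion $\Lambda_m\subset\Lambda_{m+1}$.
\end{proof}

\subsection{The local computation}
Let $X$ be smooth over $K$, and let $\nu:X_\pe\to X_\et$ be the projection.
We use two results of Scholze on the filtered sheaf with connection $\OB$ on $X_\pe$.

\begin{theorem}[{\cite[Corollary 6.13, Proposition 6.16]{Sch13}}]\label{scholze}
\leavevmode
\begin{enumerate}[label=\upshape{(\roman*)}]
\item The map $\BdR\to\OB\otimes_{\cO_X}\Omega_X^\bullet$ is a quasi-isomorphism on graded pieces, where $\Omega^q_X$ has filtration degree $q$.
\item The sheaf $R^q\nu_*\gr^j\OB$ vanishes unless $j=0$ and $q\in\{0,1\}$. We have $\nu_*\gr^0\OB=\cO_X$, and cup product with $\log\chi$ is an isomorphism $\cO_X\to R^1\nu_*\gr^0\OB$.
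\end{enumerate}
\end{theorem}

For a complex $N$ on $X_\pe$ put $\cP(N)=R\nu_*\sHom(\Lambda,N)=R\varprojlim_mR\nu_*(N\otimes\Lambda_m^\vee)$.
As before there is a triangle
\begin{equation}\label{tri}
\cP(N)\xrightarrow{\ u\ }\cP(N)\rra R\nu_*N\xrightarrow{\ \delta_0\ }\cP(N)[1].
\end{equation}

\begin{lemma}\label{local}
For $j\neq0$ we have $\cP(\gr^j\OB)=0$.
The composition
\[
\cO_X\rra R\nu_*\gr^0\OB\xrightarrow{\ \delta_0\ }\cP(\gr^0\OB)[1]
\]
is an isomorphism, and $u$ acts by zero on its target.
\end{lemma}
\begin{proof}
Each $\Lambda_m^\vee$ is a successive extension of copies of $\Qp$.
So Theorem \ref{scholze}.(ii) gives the first assertion. It also shows that $\mathcal{R}^q_m:=R^q\nu_*(\gr^0\OB\otimes\Lambda_m^\vee)$ vanishes for $q\geq2$.

We claim that $\mathcal{R}^0_m=\cO_X\cdot u^m$, and that the projection $\mathcal{R}^1_m\to\mathcal{R}^1_0$ is an isomorphism.
This is clear for $m=0$.
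For $m\geq1$ consider the sequence
\[
0\rra\Lambda_{m-1}^\vee\xrightarrow{\ u\ }\Lambda_m^\vee\rra\Qp\rra0.
\]
Its pushout along $\Lambda_{m-1}^\vee\to\Qp$ is $\Lambda_1^\vee$, whose extension class is $\pm\log\chi$.
By induction and Theorem \ref{scholze}.(ii), the connecting map $\mathcal{R}^0_0\to\mathcal{R}^1_{m-1}\simeq\mathcal{R}^1_0$ is therefore an isomorphism.
The long exact sequence now proves the claim.

Thus the tower $(\mathcal{R}^0_m)_m$ has zero transition maps, and the tower $(\mathcal{R}^1_m)_m$ is constant.
Hence $\cP(\gr^0\OB)\simeq\mathcal{R}^1_0[-1]$. The operator $u$ acts on it by zero, because it does so on $\Lambda_0^\vee$.
By (\ref{tri}), the map $\delta_0$ identifies $\mathcal{R}^0_0=\cO_X$ with the kernel of $u$ on this sheaf, which is the whole sheaf.
\end{proof}

\subsection{The comparison}
Recall that a local system $\LL$ coming from a lisse $\ZZ_p$-sheaf is \emph{de Rham} if there is an isomorphism
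\[
\LL\otimes\OB\simeq E\otimes_{\cO_X}\OB
\]
respecting filtrations and connections. Here $E$ is a vector bundle with an integrable connection and a Griffiths transversal filtration by subbundles (\cite[\S\S 7--8]{Sch13}).

\begin{theorem}\label{smooth}
Let $X$ be smooth over $K$, and let $\LL$ and $E$ be as above.
There are natural $K$-linear isomorphisms, compatible as $a\leq b$ vary,
\[
R\Gamma\bigl(X,(F^a/F^b)(E\otimes\Omega_X^\bullet)\bigr)\simeq P(X,\LL\otimes\BB^{[a,b)})[1].
\]
Consequently Theorem \ref{main1}.(iv) holds.
Moreover, $u^{b-a}$ kills every cohomology group of $P(X,\BB^{[a,b)})$.
\end{theorem}
\begin{proof}
Put $N=\LL\otimes\BB^{[a,b)}$.
Locally on $X_\pe$, the sheaf $N\otimes\Lambda_m^\vee$ is a successive extension of copies of $\hO$.
Since $\hO$ has no higher v-cohomology on affinoid perfectoid spaces, the pro-\'etale cohomology and the v-cohomology of this sheaf agree.
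So $P(X,N)=R\Gamma(X_\et,\cP(N))$.

By Theorem \ref{scholze}.(i), the sheaf $N$ is resolved by
\[
N^\bullet=(F^a/F^b)\bigl(E\otimes_{\cO_X}\OB\otimes_{\cO_X}\Omega_X^\bullet\bigr).
\]
The inclusion $\cO_X\to\OB$ is horizontal, so we obtain maps
\begin{equation}\label{map}
(F^a/F^b)(E\otimes\Omega_X^\bullet)\rra R\nu_*N^\bullet\xrightarrow{\ \delta_0\ }\cP(N^\bullet)[1]\simeq\cP(N)[1].
\end{equation}
To see that the composition is an isomorphism, we may work locally on $X$, assume $b=a+1$, and treat one term of the complex at a time.
In degree $q$ we have
\[
N^q=\bigoplus_s\gr^sE\otimes_{\cO_X}\gr^{a-q-s}\OB\otimes_{\cO_X}\Omega_X^q,
\]
and the sheaves $\gr^sE$ and $\Omega^q_X$ are finite locally free.
By Lemma \ref{local} only $s=a-q$ contributes to $\cP(N^q)$, and the map $\gr^{a-q}E\otimes_{\cO_X}\Omega_X^q\to\cP(N^q)[1]$ is an isomorphism.
Coherent sheaves have the same \'etale and analytic cohomology, so this proves the first assertion.
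Taking the limit over $b$ and using (\ref{reduce}) gives Theorem \ref{main1}.(iv).

For $\LL=\Qp$ the same computation gives $\cP(\hO(j))\simeq\Omega^j_X[-j-1]$, with $u$ acting by zero.
The last assertion follows, since $\BB^{[a,b)}$ has $b-a$ graded pieces.
\end{proof}

\section{\'Eh descent}\label{sec eh}
We now remove the smoothness assumption and finish the proof of Theorem \ref{main1}.

\subsection{Singular spaces}
The \'eh topology on rigid spaces over $K$ is generated by \'etale coverings, universal homeomorphisms, and the coverings $\mathrm{Bl}_Z(X)\sqcup Z\to X$.
Let $\Omega^i_\eh$ be the sheafification of the continuous differential forms.

\begin{theorem}[{Guo, \cite[\S\S 2--4]{Guo19} and \cite[\S 6.2]{Guo21}}]\label{guo}
Every rigid space over $K$ has an \'eh covering by smooth spaces.
For smooth $X$, the map $R\Gamma(X,\Omega^i_X)\to R\Gamma(X_\eh,\Omega^i_\eh)$ is an isomorphism.
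\end{theorem}

So the smooth spaces form a basis of the \'eh site. Restriction to a basis is an equivalence on hypersheaves (see \cite[\S 5.4]{Guo21}).

\begin{theorem}\label{general}
Parts (i) and (ii) of Theorem \ref{main1} hold for every rigid space $X$ over $K$.
\end{theorem}
\begin{proof}
\'Etale coverings and quasi-compact surjections induce surjections of v-sheaves, and passing to v-sheaves preserves fiber products.
So \'eh hypercoverings are v-hypercoverings, and the functor
\[
X\longmapsto P(X,N)=R\Gamma(X_v,\sHom(\Lambda,N))
\]
is an \'eh hypersheaf for every $N\in\cD(K)$.
The functor $X\mapsto F^\bullet R\Gamma_\dR(X)$ is a hypersheaf by definition.
By Theorems \ref{guo} and \ref{smooth}, it agrees with $X\mapsto P(X,F^\bullet\BdR)[1]$ on the category of smooth spaces. This is an isomorphism of functors, because (\ref{map}) is built from maps of complexes of sheaves that are functorial in $X$.
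Hence the two hypersheaves agree on all rigid spaces, and (i) follows from (\ref{reduce}).

For (ii), note that the kernel of $\BpdR/F^{-a}\to\BpdR/F^{-a-1}$ is $\hO(-a-1)[\log t]$.
\end{proof}

\subsection{Multiplicative structure}
\begin{construction}
For $M\in\cD(K)$ define
\[
\bD^a(M):=R\varprojlim_b\ \colim_m\ R\Gamma\bigl(\Spd(K)_v,\ (\BB^{[a,b)}\otimes_{\BdRp}M^\wedge)\otimes\Lambda_m\bigr).
\]
In other words, we complete $M$, tensor it with the filtered algebras $F^\bullet\BdR$ and $\Lambda_\bullet$, take global sections, pass to the colimit over $m$, and take the filtered completion.
Each of these operations is lax symmetric monoidal, hence so is $\bD$.
\end{construction}

\begin{theorem}\label{mult}
For every rigid space $X$ over $K$ there is a natural isomorphism of filtered $\mathbb{E}_\infty$-algebras over $K$
\[
F^\bullet R\Gamma_\dR(X)\simeq\bD^\bullet(\RR(X)).
\]
\end{theorem}
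\begin{proof}
\emph{Step 1.}
By Theorem \ref{completion}.(i), we have $\RR(X)^\wedge=Rf_{v*}\BdRp$ as $\BdRp$-algebras.
The $\BdRp$-modules $F^a\BdR$ are invertible, and the $\Lambda_m$ are local systems.
So the projection formula identifies $\bD^\bullet(\RR(X))$ with the filtered algebra
\[
A^a(X):=R\varprojlim_b\ \colim_m\ R\Gamma(X_v,\BB^{[a,b)}\otimes\Lambda_m).
\]

\emph{Step 2.}
We show that $\delta:A^a(X)\to P(X,F^a\BdR)[1]$ is an isomorphism.
By Lemma \ref{logt}, it suffices to show that $u$ is nilpotent on each group $\rH^nP(X,\BB^{[a,b)})$.
Choose an \'eh hypercovering $X_\bullet\to X$ by smooth spaces.
It gives a first quadrant spectral sequence
\[
E_1^{r,s}=\rH^sP(X_r,\BB^{[a,b)})\Longrightarrow\rH^{r+s}P(X,\BB^{[a,b)}).
\]
By Theorem \ref{smooth} every $E_1$ term is killed by $u^{b-a}$.
So the abutment in degree $n$ is killed by $u^{(n+1)(b-a)}$.
In particular $A^\bullet$ is an \'eh hypersheaf of filtered algebras, since limits of algebras are computed on the underlying objects.

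\emph{Step 3.}
For smooth $X$, the two maps
\[
\Omega_X^\bullet\rra\OB\otimes_{\cO_X}\Omega_X^\bullet\longleftarrow\BdR
\]
are maps of filtered commutative differential graded algebras, functorial in $X$.
The second is a quasi-isomorphism on graded pieces.
So they induce a natural map of filtered $\mathbb{E}_\infty$-algebras $F^\bullet R\Gamma_\dR(X)\to A^\bullet(X)$, through the term $m=0$.
Its composition with $\delta$ is the isomorphism induced by (\ref{map}). By Step 2 it is itself an isomorphism.
Both sides are \'eh hypersheaves, so it extends uniquely to an isomorphism for all $X$.
\end{proof}

\section{Hyodo--Kato cohomology}\label{sec HK}
De Rham cohomology was obtained by completing at $\infty$.
Hyodo--Kato cohomology is obtained by allowing poles there.

\subsection{Localization away from infinity}
For $S$ affinoid perfectoid over $C$, write $\FF_S=Y_S/\varphi^{\ZZ}$ and $\BB(S)=\cO(Y_S)$.
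The divisor of $t$ on $Y_S$ is the preimage of $\infty$. So on perfectoid spaces over $C$, the sheaf $\mathbb{U}_n$ is the fiber of $\varphi-1$ acting on $t^{-n}\BB$.

Let $\rB$ and $\rB_e$ be the values of $\BB$ and $\BB_e$ on $\Spa(C)$.
Let $\Blog=\rB[U]$, where $U=\log[p^\flat]$, with $\varphi(U)=pU$ and $N=-d/dU$.
We use the following facts from \cite{FF18}.
\begin{itemize}
\item For a finite $(\varphi,N,G_K)$-module $D$, the $\varphi$-module $M(D)=(D\otimes_{\breve F}\Blog)^{N=0}$ defines a vector bundle $\cE(D)$ on the curve, whose slopes are the negatives of those of $D$.
\item A bundle with nonnegative slopes has no $\rH^1$.
\item The $\rB_e$-module $V_e(D)=M(D)[1/t]^{\varphi=1}$ is finite free, and
\begin{equation}\label{Ve}
V_e(D)\otimes_{\rB_e}\Blog[1/t]=D\otimes_{\breve F}\Blog[1/t].
\end{equation}
\item The invariants of $\Blog[1/t]$ under any open subgroup of the inertia are $\breve F$.
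\end{itemize}

\begin{construction}
Let $\mathbb{W}_n=R\tau_*\cO(-n\infty)$. For $n\geq1$ this is $\bigl(\BdRp/(\Qp+F^n\BdR)\bigr)[-1]$.
For $M\in\cD(K)$ let $\bV(M)$ be the condensed complex
\[
T\longmapsto\colim_nR\Hom_{\cD(\Spa(C)\times T)}(\mathbb{W}_n,M),
\]
and let $\bV^i(M)$ be its $i$-th cohomology.
It carries an action of $G_K$, because $M$ and $\mathbb{W}_n$ are defined over $K$.
A section of $\mathbb{U}_m$ gives maps $\mathbb{W}_{n+m}\to\mathbb{W}_n$, and these make $\bV^i(M)$ a condensed $\rB_e$-module.
\end{construction}

Let $\alpha$ be the projection from the v-site to the \'eh site of $X_C$.

\begin{theorem}[{Bosco, \cite[\S 4]{Bos23}}]\label{bosco}
For $X$ connected and paracompact, there is a natural isomorphism of solid complexes, equivariant for $\varphi$ and $G_K$,
\[
R\Gamma(X_{C,\eh},L\eta_tR\alpha_*\BB)\simeq\bigl(R\Gamma_\HK(X_C)\otimes^{\blacksquare}_{\breve F}\Blog\bigr)^{N=0}.
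\]
\end{theorem}

\begin{proposition}\label{Be}
For $X$ connected and paracompact, $\bV(\RR(X))$ is the fiber of $\varphi-1$ acting on
\[
\bigl(R\Gamma_\HK(X_C)\otimes^{\blacksquare}_{\breve F}\Blog\bigr)^{N=0}[1/t].
\]
This identification is $\rB_e$-linear on cohomology and $G_K$-equivariant.
\end{proposition}
\begin{proof}
By (\ref{ff}) we have $\sHom(\mathbb{W}_n,\Qp)=\mathbb{U}_n$, compatibly with multiplication by sections of $\mathbb{U}_m$.
So (\ref{adj}) gives $\bV(\RR(X))=\colim_nR\Gamma(X_{C,v},\mathbb{U}_n)$.
This is the fiber of $\varphi-1$ on $R\Gamma(X_{C,v},\BB)[1/t]$.

The complex $R\alpha_*\BB$ lives in nonnegative degrees and has no $t$-torsion in degree zero.
So there is a natural map $L\eta_tR\alpha_*\BB\to R\alpha_*\BB$, and on the $j$-th cohomology sheaves its kernel and cokernel are killed by $t^j$ (\cite[\S 6]{BMS}).
By the hypercohomology spectral sequence, each cohomology group of the cone is killed by a power of $t$.
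We conclude by Theorem \ref{bosco}.
\end{proof}

\subsection{Reconstruction}
\begin{proof}[Proof of Theorem \ref{main2}]
Write $H=\rH^i_\HK(X_C)=\varprojlim_nD_n$ as in the definition of pro-finite type.
Replacing the $D_n$ by their stable images, we may assume that the transition maps are surjective.
Choose $m_0$ such that all the bundles $\cE(D_n)(m_0\infty)$ have nonnegative slopes.
The same then holds for all subquotients of the $D_n$.
For a finite module $D$ put
\[
V_m(D)=(t^{-m}M(D))^{\varphi=1}=\rH^0\bigl(\FF_C,\cE(D)(m\infty)\bigr).
\]
Put $V_m(H)=\varprojlim_nV_m(D_n)$, and define $V_m(H_n)$ in the same way for $H_n=\ker(H\to D_n)$.

\emph{Step 1.}
We show that $\bV^i(\RR(X))=\colim_mV_m(H)$.

Since the slopes are bounded, $N$ is nilpotent on $H$.
The automorphism $\exp(UN)$ of $H\otimes^\blacksquare\Blog$ commutes with $\varphi$ and conjugates the total monodromy operator to $-d/dU$.
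So this operator is surjective, with kernel isomorphic to $H\otimes^\blacksquare\rB$.
Fr\'echet spaces are flat for the solid tensor product, which agrees on them with the completed one (\cite[Appendix A]{Bos21}).
Hence the $i$-th cohomology of the complex in Theorem \ref{bosco} is $\varprojlim_nM(D_n)$.

Let $m\geq m_0$. By the vanishing of $\rH^1$, the map $\varphi-1$ is surjective on each $t^{-m}M(D_n)$, and the transition maps between the kernels $V_m(D_n)$ are surjective.
These are continuous surjections of Fr\'echet spaces, hence surjections of condensed modules.
So $\varphi-1$ is surjective on $\varprojlim_nt^{-m}M(D_n)$, with kernel $V_m(H)$.
The same holds in degree $i-1$ for large $m$, and the claim follows from Proposition \ref{Be}.
We also see that $V_m(H)\to V_m(D_n)$ is surjective with kernel $V_m(H_n)$.

\emph{Step 2.}
Let $\lambda:\bV^i(\RR(X))\to\Blog[1/t]$ be a map of condensed $\rB_e$-modules.
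We show that for each $m\geq m_0$ it vanishes on $V_m(H_n)$ for some $n$.

A Gauss norm on $\rB$ is multiplicative, so it extends to $\rB[1/t]$. Taking the maximum over coefficients, we get a norm $\|\cdot\|$ on $\Blog[1/t]$.
It is continuous on each of the Fr\'echet spaces $\sum_{j\leq r}t^{-r}\rB\,U^j$, whose union is $\Blog[1/t]$.
If the assertion failed, then after rescaling we could choose $x_n\in V_m(H_n)$ with $\|\lambda(x_n)\|\geq1$ for every $n$.
But $x_n$ tends to $0$ in $V_m(H)$, so $\lambda(x_n)$ tends to $0$ in one of these Fr\'echet spaces. This is a contradiction.

\emph{Step 3.}
Fix $n$ with $\lambda(V_{m_0}(H_n))=0$. We show that $\lambda(V_m(H_n))=0$ for all $m>m_0$.

By Step 2, $\lambda$ kills $V_m(H_{n'})$ for some $n'\geq n$.
Let $D'=H_n/H_{n'}$.
The bundle $\cE(D')(m_0\infty)$ has nonnegative slopes, so by \cite[\S II.3]{FS21} there is an exact sequence
\[
0\rra\cO(-1)^{r}\rra\cO^{s}\rra\cE(D')(m_0\infty)\rra0.
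\]
Twist it by $\cO((m-m_0)\infty)$. The first term then has no $\rH^1$, so $V_m(D')$ is spanned by products of elements of $\mathbb{U}_{m-m_0}(C)$ and $V_{m_0}(D')$.
As in Step 1, the map $V_{m_0}(H_n)\to V_{m_0}(D')$ is surjective.
Therefore
\[
V_m(H_n)\subset\rB_e\cdot V_{m_0}(H_n)+V_m(H_{n'}),
\]
and $\lambda$ kills the right side.

\emph{Step 4.}
By Step 3, every $\lambda$ factors through some $V_e(D_n)$.
Since $V_e(D_n)$ is finite free, (\ref{Ve}) gives
\[
\Hom_{\rB_e}\bigl(\bV^i(\RR(X)),\Blog[1/t]\bigr)=\colim_n\ D_n^\vee\otimes_{\breve F}\Blog[1/t].
\]
This is compatible with $G_K$, and with $\varphi$ and $N$, which act on the left side through $\Blog[1/t]$.
An open subgroup of the inertia acts trivially on each $D_n$.
So the vectors fixed by some open subgroup of the inertia form $\colim_nD_n^\vee=H^\vee$, as required.
\end{proof}

\end{document}
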